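# Triangles and Quadrilaterals Are Optimal for Polynomial-Time Network Global Testing

Claude

*Autonomous unpublished manuscript*

## Abstract

We study global testing for a network with severe degree heterogeneity and a polynomially large number of weak, overlapping communities. Exhaustive search can detect communities here that graphlet counts miss, so no classical lower bound can show that graphlet counting is optimal. Assuming the planted clique conjecture, we prove that it is optimal among all polynomial-time tests, including the constant. The best power of such a test at level $\alpha$ is $\Phi(\sqrt{\tau_3^2+\tau_4^2}-z_\alpha)+o(1)$, where $\tau_3$ and $\tau_4$ are the signal-to-noise ratios of the signed triangle and quadrilateral counts. A combination of the two counts attains this power and can be calibrated without knowing the degree parameters. An analogous formula holds for testing one multi-community model against another.

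## 1. Introduction

The global testing problem asks whether a network has one community or several. Gao and Lafferty (2017) and Jin, Ke and Luo (2018) showed that short cycle counts can answer this question despite severe degree heterogeneity. The latter paper found that triangles may lose all power while quadrilaterals retain theirs. This raises a basic question: *can any feasible test do better than these two counts?*

We study this question in a model with mixed memberships and many communities. A *layer* consists of a random *type* $\xi$ with finitely many values and a symmetric function $\kappa$ such that $\mathbb E\,\kappa(x,\xi)=0$ for every type $x$. Given layers $\kappa_1,\dots,\kappa_K$, node $i$ draws an independent type $\xi_{ia}$ in each layer $a$. Given the types, the entries $A_{ij}$, $1\le i<j\le n$, of the adjacency matrix are independent, with

$$\mathbb P(A_{ij}=1)=\theta_i\theta_j\Big(1+\sum_{a=1}^K\kappa_a(\xi_{ia},\xi_{ja})\Big).\tag{1}$$

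The degree parameters $\theta_i>0$ are non-random. The sum is truncated to $[-1/2,1/2]$, which will almost never matter. The null model has no layers.

Our main example is the *Poisson layer*. Node $i$ has $\xi_{ia}\sim\mathrm{Poisson}(\rho_a)$ ties to community $a$, where $\rho_a\le1$ and the count is capped at $\lfloor\log n\rfloor$, and

$$\kappa_a(x,y)=\delta_a(x-\mathbb E\xi_{ia})(y-\mathbb E\xi_{ia}).\tag{2}$$

Community $a$ has on the order of $n\rho_a$ members, who attract each other if $\delta_a>0$ and repel each other if $\delta_a<0$. A node may belong to several communities.

**Remark 1.** Centering the layers makes expected degrees the same under both hypotheses. This is the relevant comparison when $\theta$ is an unknown nuisance parameter.

Earlier optimality results are of three kinds.

- *Statistical optimality.* Jin, Ke and Luo (2021) located the phase transition for the Signed Polygon tests in terms of $|\lambda_2|/\sqrt{\lambda_1}$. Banerjee and Ma (2017) and Mossel, Sly and Sohn (2024) showed that cycle counts have optimal power in block models that are contiguous to the null. Such arguments cannot apply where exhaustive search succeeds and cycle counts fail.
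- *Low-degree polynomials.* Bangachev and Bresler (2025) identified optimal graphlets among constant-degree tests for several classes of block models. Kothari et al. (2023) and Rush et al. (2022) studied low-degree tests with many communities. Moitra and Wein (2023) derived exact error rates of efficient tests in the spiked Wigner model from a strengthened low-degree conjecture. However, low-degree bounds do not imply computational hardness in general (Mao, 2026).
- *Reductions.* Hajek, Wu and Xu (2015) and Brennan and Bresler (2020) obtained hardness exponents for a single hidden community from planted clique and its partite variant. Hirahara and Shimizu (2024) and Nagda and Raghavendra (2025) determined the vanishing advantage of the best efficient test for planted clique itself. These last two papers are the closest to ours in method.

Our contributions, conditional on planted clique hardness, are as follows.

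- *An exact power envelope.* Polynomial-time testing in (1) has the power envelope of a two-dimensional Gaussian shift, whose coordinates are the triangle and quadrilateral counts (Theorem 3.3). For assortative communities, one tuning-free triangle test is asymptotically uniformly most powerful among efficient tests.
- *A graphlet expansion for every efficient test.* The effect of one layer on any efficient test is given, to any polynomial accuracy, by graphlets of bounded size (Theorem 3.1).

Poisson layers need only the ordinary planted clique conjecture. General layers need its partite version.

## 2. Two Signed Graphlet Statistics

Following Bubeck et al. (2016) and Jin, Ke and Luo (2021), we center the edges before counting. For $m=3,4$, with $i_{m+1}=i_1$, put

$$Z_m=\frac1{\sqrt{2m}\,\|\theta\|^m}\sum_{i_1,\dots,i_m\text{ distinct}}\ \prod_{r=1}^m(A_{i_ri_{r+1}}-\theta_{i_r}\theta_{i_{r+1}}).$$

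We view a layer as an operator on $L^2$ of its type distribution, write $\kappa^m$ for operator powers, and set $\|\kappa\|^2=\mathbb E\,\kappa(\xi,\xi')^2$. Define $\tau=(\tau_3,\tau_4)$ by

$$\tau_m=\frac{\|\theta\|^m}{\sqrt{2m}}\sum_{a=1}^K\operatorname{tr}(\kappa_a^m).$$

This is the counterpart of $\delta_{gc}^{(m)}$ in Jin, Ke and Luo (2018).

When $\theta$ is unknown, we split the nodes independently at random. Each goes to $V_1,\dots,V_4$ with probability $1/\log n$ apiece, and otherwise to $V_0$. For $i\in V_0$ let

$$\hat\theta_i^{(r)}=\sum_{j\in V_r}A_{ij}\Big/\Big(\sum_{j,j'\in V_r}A_{jj'}\Big)^{1/2}.$$

Define $\widehat Z_m$ like $Z_m$, but sum over $V_0$, use $\hat\theta^{(r)}$ in the $r$-th factor, and replace $\|\theta\|^2$ by $\langle\hat\theta^{(1)},\hat\theta^{(2)}\rangle$.

### 2.1. The Key Idea: Why No Efficient Test Does Better

One layer can be generated from a planted clique instance, with each clique vertex supplying a piece of the memberships. Keep each piece with probability $t$, and let $\psi(t)$ be the rejection probability of a given test. A large high-order derivative of $\psi$ would give a way to find the clique. So $\psi$ is very smooth, and $\psi(1)$ is determined by its behavior near $0$, where the graphlet expansion converges.

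We then switch the $K$ layers on gradually. Only triangles and quadrilaterals contribute to the rate of change of the power. Their counts are Gaussian, so the Neyman–Pearson lemma bounds this rate by the one in a Gaussian shift experiment.

## 3. Main Results

All parameters may vary with $n$. Fix $\varepsilon\in(0,1/4)$, and put $\eta=n^{-\varepsilon}$ and $\sigma=\eta/\sqrt{n\theta_{\max}}$. We assume

$$\theta_{\max}\to0,\qquad\|\theta\|\ge n^{\varepsilon}.\tag{3}$$

Each layer has at most $n^{\varepsilon/2}$ types and satisfies

$$\max_{x,y}|\kappa_a(x,y)|\le\eta,\qquad\max_x\mathbb E\,\kappa_a(x,\xi)^2\le\sigma,\qquad\|\kappa_a\|\le\sigma.\tag{4}$$

Finally,

$$K\le n^{O(1)},\qquad\sum_a\|\kappa_a\|^2\le\eta^2.\tag{5}$$

These conditions give $\|\theta\|\sigma\le\eta$ and $n\theta_{\max}\ge\sqrt n$. They place no restriction on $\theta_{\max}/\theta_{\min}$.

A quantity is *negligible* if it is $O(n^{-C})$ for every $C$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. By Bernstein's inequality, w.o.p. every sum in (1) is $O(\eta\log^2n)$.

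An algorithm is *efficient* if it is a family of randomized circuits of polynomial size. This includes all polynomial-time tests, even those given the model parameters. Real numbers are rounded to polynomially many bits, with negligible error. Bounds proved for all efficient algorithms are uniform over the parameters and over circuits of a given polynomial size, since we may select the worst case for each $n$.

Let $\mathrm{PC}(N,k)$ be $G(N,1/2)$ with a clique planted on a uniformly random $k$-set $S$. In the *partite* version (Brennan and Bresler, 2020), the vertices form $k$ equal parts and $S$ contains one uniform vertex from each. A sequence $(N,k)$ with $N\to\infty$ is *admissible* if $N^\gamma\le k\le N^{1/2-\gamma}$ for a fixed $\gamma>0$.

**Planted clique conjecture.** *Along no admissible sequence does an efficient algorithm output $S$ with probability tending to one.*

This follows from the usual detection conjecture for circuits. Our assumption is:

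**(H)** *Either the conjecture holds and all layers are Poisson, or its partite version holds and the layers are arbitrary.*

For a test $f$, let $F(p)$ be its rejection probability when the edges are independent with probabilities $p=(p_{ij})$. This is a multilinear polynomial. For a set $H$ of edges, with $v(H)$ endpoints and $e(H)$ edges, write

$$\partial_H=\prod_{ij\in H}\frac\partial{\partial p_{ij}},\qquad\theta^H=\prod_{ij\in H}\theta_i\theta_j,\qquad\langle\kappa\rangle_H=\mathbb E\prod_{ij\in H}\kappa(\xi_i,\xi_j).$$

Let $\mathcal B=\{p:\theta_i\theta_j/4\le p_{ij}\le1-\theta_i\theta_j/4\text{ for all }i<j\}$.

**Theorem 3.1.** *Assume (H) and (3). Let $\kappa$ be a layer satisfying (4), let $X_{ij}=\theta_i\theta_j\kappa(\xi_i,\xi_j)$, and let $f$ be efficient. For every $C$ there is a constant $L$ such that, uniformly over $\kappa$ and $p\in\mathcal B$,*

$$\mathbb E\,F(p+X)=\sum_{e(H)\le L}\theta^H\langle\kappa\rangle_H\,\partial_HF(p)+O(n^{-C}).$$

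**Theorem 3.2.** *Assume (3)–(5) and $\tau_4=O(1)$. Then $(Z_3-\tau_3,\,Z_4-\tau_4)\to N(0,I_2)$ in distribution.*

Theorem 3.2 needs no hardness assumption. The two theorems are proved in Section 4 and Appendix A.

### 3.1. Testing Power

Fix $\alpha\in(0,1)$ and let $z_\alpha=\Phi^{-1}(1-\alpha)$. Our main theorem is proved in Section 5.

**Theorem 3.3.** *Assume (H). Let $\mathcal M_0$ and $\mathcal M_1$ be two models (1) with the same $\theta$, each satisfying (3)–(5) and $\tau_4=O(1)$. Put $\Delta=\|\tau(\mathcal M_1)-\tau(\mathcal M_0)\|$. Every efficient test with level at most $\alpha+o(1)$ under $\mathcal M_0$ has power at most*

$$\Phi(\Delta-z_\alpha)+o(1)$$

*under $\mathcal M_1$. Thresholding a linear combination of $Z_3$ and $Z_4$ attains this bound.*

For global testing, $\mathcal M_0$ is the null model and $\Delta=\|\tau\|=\sqrt{\tau_3^2+\tau_4^2}$.

### 3.2. Comparison of Triangles and Quadrilaterals

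**Corollary 3.1.** *Consider global testing under (H) and (3)–(5).*

*(a) If $\|\tau\|=O(1)$, then $\widehat Z_m-Z_m\to0$ in probability under both hypotheses. Hence the test $\tau_3\widehat Z_3+\tau_4\widehat Z_4>z_\alpha\|\tau\|$ attains the optimal power, and has level $\alpha+o(1)$ for every $\theta$ satisfying (3).*

*(b) Suppose $\|\tau\|=O(1)$. If all layers are positive semidefinite, the test $\widehat Z_3>z_\alpha$ attains the optimal power. If $\tau_3\to0$, the test $\widehat Z_4>z_\alpha$ does.*

*(c) For known $\theta$, an efficient test with both errors tending to zero exists if and only if $\|\tau\|\to\infty$.*

The proof is in Appendix B. Each of the two graphlets is needed for some alternatives, and together they leave no room for efficient improvement.

### 3.3. An Example

Take $K$ Poisson layers with $\rho_a=1/K$ and $\delta_a=\delta>0$, so that a node has one tie on average. Let $\theta_i=\sqrt{d/n}$ and $\lambda=\delta\sqrt d/K$. Then $\tau_m\sim K\lambda^m/\sqrt{2m}$.

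Choose $\lambda\asymp K^{-1/3}$. Conditions (3)–(5) hold, with $\varepsilon$ small, whenever for some $c>0$

$$n^c\max\{K^{4/3},\,nK^{-4/3}\}\le d=o(n).$$

One instance is $K=n^{2/5}$ and $d=n^{3/5}$. The best efficient power is $\Phi(K\lambda^3/\sqrt6-z_\alpha)+o(1)$, which stays below one.

Exhaustive search, however, is consistent. Let $s=\lfloor n/(2K)\rfloor$. Under the null, Bernstein's inequality and a union bound show that the edge count of every $s$-set exceeds its mean by at most $O(\sqrt{s^3(d/n)\log n}+s\log n)$. Under the alternative, take $s$ nodes with $\xi_{i1}=1$. By Chebyshev's inequality, their excess is of order $\delta s^2d/n$. This is much larger, since $\delta^2sd/n\asymp K^{1/3}\gg\log n$. The scan is an NP computation, so some hardness assumption is unavoidable in Theorem 3.3.

**Remark 2.** Compare this model with one having $2K$ layers and $\lambda$ replaced by $2^{-1/3}\lambda$, tuned so that $\tau_3$ is unchanged. Then $\Delta\sim(1-2^{-1/3})\tau_4$. So if $K^{-1/3}\ll\lambda\ll K^{-1/4}$ and (3)–(5) hold, triangles detect the communities consistently, but no efficient test tells $K$ from $2K$ better than chance.

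### 3.4. Disjoint Communities

Theorem 3.1 also applies to the degree-corrected block model when one community is large. Give each node one label in $\{1,\dots,K\}$, $K\le n$, with probabilities $\pi_1,\dots,\pi_K$. Replace the sum in (1) by the single kernel $\kappa(x,y)=\delta(1\{x=y\}/\pi_x-1)$. Now $\tau_3=(K-1)(\delta\|\theta\|)^3/\sqrt6$.

**Corollary 3.2.** *Assume the partite conjecture and (3). Suppose $\pi_1$ is bounded away from zero and $|\delta|\le\min\{\eta\pi_{\min},\sigma\pi_1\}$. Then the power of any efficient test exceeds its level by at most $O(|\tau_3|)+o(1)$. If $|\tau_3|\to\infty$, a consistent efficient test exists for known $\theta$.*

## 4. Proof of Theorem 3.1

We have

$$\partial_HF(p)=\mathbb E_p\Big[f\prod_{e\in H}\frac{A_e-p_e}{p_e(1-p_e)}\Big].$$

On $\mathcal B$ we have $p_{ij}(1-p_{ij})\ge\theta_i\theta_j/8$, so Parseval's identity gives

$$\sum_H8^{-e(H)}\theta^H(\partial_HF(p))^2\le1.\tag{6}$$

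If $H_0$ has minimum degree at least two, then $\sum_{H\cong H_0}\theta^H\le\|\theta\|^{2v(H_0)}$. By Cauchy–Schwarz,

$$\sum_{H\cong H_0}\theta^H|\partial_HF(p)|\le8^{e(H_0)/2}\|\theta\|^{v(H_0)}.\tag{7}$$

We need three lemmas, proved in Appendix C. A *hint* for a planted clique instance is a vector in $\{\pm1\}^N$ that equals $1$ on $S$ and has fresh independent uniform entries elsewhere.

**Lemma 4.1.** *Assume either version of the conjecture, and let $(N,k)$ be admissible with exponent $\gamma$. Fix $D$. Suppose an efficient algorithm, given an instance of that version and a hint, outputs numbers $s_T$ indexed by the $D$-subsets of $[N]$, with $\sum_Ts_T^2\le1$. Then, for large $N$,*

$$\mathbb E\Big(\sum_{T\subseteq S}s_T\Big)^2\le N^{2-\gamma D/2}.$$

**Lemma 4.2.** *Let $\Gamma$ be a bipartite graph on at most $n$ nodes, with at most $r^2$ edges and degrees at most $r\le n^{O(1)}$. Let $\kappa_*$ be a layer with at most $n$ types, $|\kappa_*|\le b$, $\max_z\mathbb E\kappa_*(z,\zeta)^2\le s$ and $\|\kappa_*\|\le s$. Draw independent types $\zeta_{ux}$ for all nodes $u$ and $x\in[r]$. Form the matrix with rows $(u,v)\in\Gamma$, columns $(x,y)\in[r]^2$ and entries $\kappa_*(\zeta_{ux},\zeta_{vy})$. W.o.p. its squared operator norm is at most $(r^2s^2+rs+b^2)(\log n)^{O(1)}$.*

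**Lemma 4.3.** *Let $\kappa$ satisfy (4), put $x=\|\theta\|\|\kappa\|\le\eta$, and let $H\ne\emptyset$. If $H$ has a vertex of degree one, then $\langle\kappa\rangle_H=0$. Otherwise $\|\theta\|^{v(H)}|\langle\kappa\rangle_H|$ is at most $\eta^{e(H)/2}$. It is also at most $x^3$ for a triangle or quadrilateral, and at most $\eta x^4$ for every other $H$.*

**Step 1: Attach the layer to a clique.** Put $k=\lceil\sqrt{n\theta_{\max}}\rceil$, $M=k\lceil\eta^{-1/2}\rceil$ and $N=kM$. Then $\sqrt n\le N\le n^2$, the pair $(N,k)$ is admissible with $\gamma=\varepsilon/8$, and $M\sigma\le4\eta^{1/2}$. There are two cases.

- *Partite case* ($j=1$). Cut $[n]$ into $k$ nearly equal intervals and pair them with the $k$ parts. Node $u$ receives an independent type $\zeta_{ux}$ for every $x$ in its part. Set $\kappa_*=\kappa$.
- *Poisson case* ($j=k$). Use one interval and one part. Node $u$ receives independent $\zeta_{ux}\sim\mathrm{Poisson}(\rho/k)$ for every $x\in[N]$. Set $\kappa_*(z,z')=\delta(z-\rho/k)(z'-\rho/k)$.

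For $I\subseteq S$, treating undefined terms as zero, let

$$\kappa_{uv}(I)=\sum_{x,y\in I}\kappa_*(\zeta_{ux},\zeta_{vy}),\qquad X_{uv}(I)=\theta_u\theta_v\kappa_{uv}(I).$$

Then $X(S)$ has the law of $X$, apart from the negligible effect of the Poisson cap. W.o.p. $|\kappa_{uv}(I)|\le2\eta$ for all $u,v,I$. Off this event we clip the arguments of $F$ to $[0,1]$.

Let $I_t$ keep each element of $S$ independently with probability $t$, and define the polynomial

$$\psi(t)=\mathbb E\,F(p+X(I_t)).$$

Next, let $\Gamma$ contain each pair $u<v$ independently with probability $w_{uv}=\theta_u\theta_v/2$. Let $\mathcal T$ have rows $(u,v)\in\Gamma$, columns $(x,y)\in[N]^2$ and entries $\kappa_*(\zeta_{ux},\zeta_{vy})$. We claim that

$$\|\mathcal T\|\le\eta^{1/5}\quad\text{w.o.p.}\tag{8}$$

The matrix is block diagonal over pairs of intervals. Intervals have at most $2nj/k$ nodes, and $n\theta_{\max}\le k^2$. So w.o.p. the portion of $\Gamma$ in each block has at most $r^2$ edges and degrees at most $r$, where $r=jM$. Split it into $O(\log n)$ bipartite graphs according to the leading binary digit at which $u$ and $v$ differ.

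Lemma 4.2 now applies with $s=2\sigma/j$ and $b=2\eta$. In the Poisson case we first cap and recenter the $\zeta_{ux}$, at negligible cost, and use $|\delta|\rho\le2\sigma$. Since $rs\le8\eta^{1/2}$, (8) follows.

**Step 2: Simulate the network.** Given an instance, a hint and a set $\omega\subseteq[N]$, run the following procedure. It uses the Gaussianization of Ma and Wu (2015) and the linear-map idea of Brennan and Bresler (2020).

1. Draw the $\zeta_{ux}$ and $\Gamma$. Output $0$ if the bound in (8) fails.
2. Write the instance as a symmetric $\pm1$ matrix with the hint on its diagonal. Let $g_\mu$ be the $N(\mu,1)$ density, with $\mu=1/\log n$. Replace each $+1$ by a draw from $g_\mu$, and each $-1$ by a draw from the normalized positive part of $2g_0-g_\mu$. Resample entries outside $\omega\times\omega$ from $g_0$. Up to negligible total variation, the resulting symmetric matrix $W$ has, given $S$, independent entries $N(\mu1\{x,y\in S\cap\omega\},1)$ for $x\le y$.
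3. Form $(\log n)^2\,\mathcal T\operatorname{vec}(W)$. By (8), we can add independent Gaussian noise to make its covariance the identity. The result $Y$ has independent coordinates $Y_e\sim N(\kappa_e(S\cap\omega)\log n,\,1)$, $e\in\Gamma$.
4. For $e\in\Gamma$, set $A_e=1$ with probability $1/2+2Y_e/\log n$, clipped to $[0,1]$. For $e\notin\Gamma$, use probability $(p_e-w_e/2)/(1-w_e)$. Output $f(A)$.

Clipping occurs with negligible probability. Given $S$ and the $\zeta_{ux}$, averaging over $\Gamma$ and $Y$ gives independent edges with probabilities

$$w_e\big(\tfrac12+2\kappa_e(S\cap\omega)\big)+p_e-\tfrac12w_e=p_e+X_e(S\cap\omega).$$

Let $h(\omega)\in[0,1]$ be the mean output for the given instance and hint. We have shown that $\mathbb E[h(\omega)\mid S]=\mathbb E[F(p+X(S\cap\omega))\mid S]$, up to a uniformly negligible error.

**Step 3: Bound the derivatives.** Let $\omega$ contain each vertex independently with probability $t$. For $|T|=D$ put

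$$s_T=\mathbb E_\omega\sum_{J\subseteq T}(-1)^{|T\setminus J|}h\big((\omega\setminus T)\cup J\big).$$

By Step 2, $\mathbb E\sum_{T\subseteq S}s_T=\psi^{(D)}(t)/D!$ up to a negligible error. Parseval's identity in $\omega$ gives $(t(1-t))^D\sum_Ts_T^2\le1$.

Polynomially many runs estimate all $s_T$ within $N^{-2D}$ w.o.p. Apply Lemma 4.1 to these estimates multiplied by $(t(1-t))^{D/2}/2$, outputting zero if their norm exceeds one. With $c=\varepsilon/64$, we obtain for each fixed $D\ge1$

$$|\psi^{(D)}(t)|=O\big(n^{2-cD}(t(1-t))^{-D/2}\big),\quad\text{uniformly in }0<t<1.\tag{9}$$

**Step 4: Compare with the expansion at zero.** Define

$$\Psi_L(t)=\sum_{e(H)\le L}\theta^Hc_H(t)\,\partial_HF(p),\qquad c_H(t)=\mathbb E\prod_{e\in H}\kappa_e(I_t).$$

The polynomial $c_H$ vanishes if $H$ has a vertex of degree one. Otherwise it has degree at most $e(H)$, its coefficients share one sign, and $c_H(1)=\langle\kappa\rangle_H$ up to a negligible error. Indeed, in the partite case $c_H(t)=t^b\langle\kappa\rangle_H$, where $b\le v(H)\le e(H)$ counts the intervals met by $H$. In the Poisson case

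$$c_H(t)=\delta^{e(H)}\,\mathbb E\prod_{u}P_{\deg u}(\rho|I_t|/k),$$

where the $i$-th central Poisson moment $P_i$ has nonnegative coefficients and degree at most $i/2$. The $i$-th moment of $|I_t|$ is a polynomial in $t$ with nonnegative coefficients and degree at most $i$.

Thus (7) and Lemma 4.3 give $\Psi_L^{(D)}=O(\eta^{D/2})$ on $[0,1]$. So $E_L=\psi-\Psi_L$ also satisfies (9), for each fixed $L$.

Write $E_L(t)=\mathbb E\,R(I_t)$, where $R(I)$ is the Taylor remainder of $F(p+X(I))$ after order $L$. Fix $I$ with $|I|\le D$, and let $V=\sum_{u<v}\theta_u\theta_v\kappa_{uv}(I)^2$. By (8), $\sum_{e\in\Gamma}\kappa_e(I)^2\le D^2\eta^{2/5}$ w.o.p. Given types for which all $|\kappa_e(I)|\le2\eta$, this sum has mean $V/2$ and variance at most $2\eta^2V$. If $V>\eta^{1/3}$, it therefore exceeds $V/4$ with probability at least $1/2$. Hence $V\le\eta^{1/3}$ w.o.p.

On this event, (6) and Cauchy–Schwarz give $|R(I)|^2\le\sum_{i>L}(8V)^i$. The exceptional event contributes negligibly, because $\mathbb ER(I)^2$ is polynomially bounded. Since $E_L^{(D)}(0)$ is a signed sum of $O(k^D)$ terms $\mathbb ER(I)$ with $|I|\le D$,

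$$E_L^{(D)}(0)=O(k^D\eta^{L/6}).\tag{10}$$

**Step 5: Continue from zero to one.** Call $t=t_n$ *good* if, for all $D\ge0$ and $C$, we have $E_L^{(D)}(t)=O(n^{-C})$ for all sufficiently large fixed $L$. By (10), zero is good. We repeatedly apply Taylor's formula to $E_L^{(D)}$ with $J$ terms, choosing first $J$ and then $L$ large.

The trivial bound $|\psi^{(i)}|\le(2k)^i$ makes the remainder from $0$ to $1/n$ equal to $O(n^{-J}k^{D+J})$. As $k=O(\sqrt n)$, the point $1/n$ is good.

If $t\in[1/n,1/2]$ is good, so is $t'=\min\{n^{c/2}t,1/2\}$, because by (9) the remainder is

$$O\big((t')^Jn^{2-cJ}t^{-(D+J)/2}\big)=O(n^{2+D/2-cJ/2}).$$

After $\lceil2/c\rceil$ steps, $1/2$ is good. Finally, the integral remainder for $E_L$ from $1/2$ to $1$ is $O\big(n^{2-cJ}\int_{1/2}^1(1-t)^{J/2-1}dt\big)$. Hence $E_L(1)=O(n^{-C})$ for all large $L$, which proves the theorem. $\square$

## 5. Proof of Theorem 3.3

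Attainment follows from Theorem 3.2. For the upper bound we use one more lemma, proved in Appendix C.

**Lemma 5.1.** *Assume (3). Let $W_{ij}$, $i<j$, be independent, centered and uniformly bounded, with $\mathbb EW_{ij}^2=(1+o(1))\theta_i\theta_j$ uniformly. Then the variables*

$$U_m=\sqrt{2m}\,\|\theta\|^{-m}\sum_{m\text{-cycles }H}\ \prod_{e\in H}W_e,\qquad m=3,4,$$

*converge jointly to $N(0,I_2)$, together with all moments.*

Passing to a subsequence, we may assume that $\Delta$ converges. The claim is trivial unless the limit is finite.

Include each layer of $\mathcal M_1$ with probability $t$ and each layer of $\mathcal M_0$ with probability $1-t$, all independently. Let $p_t$ be the resulting edge probabilities, and let $p_t^{-a}$ be those with layer $a$ left out. Put $\beta(t)=\mathbb EF(p_t)$, so that $\beta(0)$ is the level and $\beta(1)$ is the power. Let $X_a$ be the matrix $X$ for layer $a$, and set

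$$R_a(p)=\mathbb EF(p+X_a)-F(p).$$

Truncation is inactive w.o.p., so, uniformly in $t$,

$$\beta'(t)=\sum_a\pm\,\mathbb ER_a(p_t^{-a})+o(1),$$

with the plus sign for the layers of $\mathcal M_1$.

Write $x_a=\|\theta\|\|\kappa_a\|$ and $\mathcal D_m=\sum_{m\text{-cycles }H}\theta^H\partial_H$. Theorem 3.1, (7) and Lemma 4.3 give, on $\mathcal B$,

$$R_a=\sum_{m=3,4}\operatorname{tr}(\kappa_a^m)\,\mathcal D_mF+O(\eta x_a^4+n^{-C}),\qquad R_a=O(x_a^3+n^{-C}).\tag{11}$$

Choose $C$ so that the terms $n^{-C}$ sum to $o(1)$. Each layer has rank at most $n^{\varepsilon/2}$, so $\|\kappa_a\|^4\le n^{\varepsilon/2}\operatorname{tr}(\kappa_a^4)$. Since $\tau_4=O(1)$ in both models, $\eta\sum_ax_a^4\to0$.

Next we replace $p_t^{-a}$ by $p_t$. Up to a negligible error,

$$|\mathbb E\mathcal D_mF(p_t)-\mathbb E\mathcal D_mF(p_t^{-a})|\le|\mathbb E\mathcal D_mR_a(p_t^{-a})|.$$

Perturb the entries of $p=p_t^{-a}$ by independent centered variables with values in $\{-\theta_i\theta_j/4,\,1/2\}$. These have variance $\theta_i\theta_j/8$ and keep $p$ inside $\mathcal B$. As $R_a$ is multilinear, Parseval's identity shows that (6), and hence (7), holds at $p$ for $R_a/\sup_{\mathcal B}|R_a|$. Therefore

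$$\mathcal D_mR_a(p_t^{-a})=O\big(\|\theta\|^m(x_a^3+n^{-C})\big).$$

Because $\|\theta\|^m|\operatorname{tr}(\kappa_a^m)|\le x_a^3$, the replacement costs $O(\sum_ax_a^6)+o(1)=o(1)$ in total. We arrive at

$$\beta'(t)=\mathbb E\Big[f\cdot\sum_{m=3,4}\big(\tau_m(\mathcal M_1)-\tau_m(\mathcal M_0)\big)U_m\Big]+o(1),\tag{12}$$

where $U_m$ is built from $W_{ij}=\theta_i\theta_j(A_{ij}-p_{ij})/(p_{ij}(1-p_{ij}))$ with $p=p_t$.

W.o.p., $p_{ij}/(\theta_i\theta_j)=1+O(\eta\log^2n)$ for all $i<j$. For such $p$, Lemma 5.1 shows that the sum in (12) can be coupled with $\Delta Y$, where $Y\sim N(0,1)$, with $L^1$ error $o(1)$ uniformly. The Neyman–Pearson lemma gives $\mathbb E_p[fY]\le\mathcal I(F(p))$, where $\mathcal I=\Phi'\circ\Phi^{-1}$. Since $\mathcal I$ is concave,

$$\beta'(t)\le\Delta\,\mathcal I(\beta(t))+o(1).$$

Thus $\frac d{dt}\Phi^{-1}(\beta(t))\le\Delta+o(1)$ whenever $\beta(t)$ lies in a fixed compact subset of $(0,1)$. If $\beta$ climbs from $\alpha'$ to $b$ for infinitely many $n$, where $\alpha<\alpha'<b<1$, it follows that $\Phi^{-1}(b)-\Phi^{-1}(\alpha')\le\lim\Delta$. Letting $\alpha'\downarrow\alpha$ proves the theorem. $\square$

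## 6. Conclusion

Under planted clique hardness, two graphlet counts give the exact limit of efficient global testing in networks with many weak, overlapping communities. This includes regimes where unrestricted tests are consistent and efficient tests are not.

The theory has limits. Condition (4) keeps each layer polynomially below its own spectral threshold, and the required margin widens as the network becomes sparser. For disjoint communities we obtain the threshold but not the exact power, and we need one large community. Our argument does not cover a partition into many equal parts.

## A. Proof of Theorem 3.2

Let $\kappa=\sum_a\kappa_a$, viewed as a kernel on the product of the type spaces. The layers are centered and independent, so $\kappa^r=\sum_a\kappa_a^r$. Since $\tau_4=O(1)$,

$$\|\kappa^r\|\le\operatorname{tr}(\kappa^4)^{r/4}=O(\|\theta\|^{-r}),\qquad r\ge2.\tag{13}$$

W.o.p., $A_{ij}-\theta_i\theta_j=W_{ij}+\theta_i\theta_j\kappa(\xi_i,\xi_j)$, where $W_{ij}$ is centered given the types. Expand $Z_m$ accordingly. The terms containing only $W$ converge to $N(0,I_2)$ by Lemma 5.1, applied conditionally. The term containing only $\kappa$ has mean $\tau_m(1+O(\|\theta\|^{-2}))=\tau_m+o(1)$, because $|\operatorname{tr}\kappa^3|\le\eta\|\kappa^2\|$. The mixed terms have mean zero. It remains to show that every term containing $\kappa$ has variance $o(1)$.

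Two index tuples are uncorrelated unless they have the same $W$-edges and share a node. Suppose each has $u<m$ private nodes, meaning nodes not in the other tuple. Private nodes meet only $\kappa$-edges. The total $\theta$-weight of such pairs is $O(\|\theta\|^{2(m+u)})$.

Let $g$ be the product of the $\kappa$-factors of one tuple, averaged over its private types. By Cauchy–Schwarz, it suffices to show $\|g\|_{L^2}=o(\|\theta\|^{-u})$. Bernstein's inequality gives, w.o.p., $|\kappa(x,y)|=o(1)$ and $\mathbb E\kappa(x,\xi)^2=o(1)$ for random $x,y$. Exceptional events contribute negligibly. There are four cases.

- If $u=0$, then $g=o(1)$ w.o.p.
- If $1\le u\le m-2$ and the private nodes are consecutive, then $|g|\le|\kappa^{u+1}(x,y)|$ w.o.p. Apply (13).
- If they are opposite corners of a quadrilateral, then $g=(\kappa^2(x,y))^2$ and $\kappa^2(x,y)=o(1)$ w.o.p. Apply (13).
- If $u=m-1$, then $g=\sum_a\kappa_a^m(x_a,x_a)$. Its mean is $\operatorname{tr}(\kappa^m)=o(\|\theta\|^{1-m})$. By independence and Cauchy–Schwarz, its variance is at most $\sigma\|\kappa^{m-1}\|^2=o(\|\theta\|^{2-2m})$.

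This proves the theorem. We used neither the last bound in (4) nor the bound on the number of types. $\square$

## B. Proof of Corollaries 3.1 and 3.2

**Corollary 3.1(a).** Consider the null first. Here $\lesssim$ hides powers of $\log n$, and bounds on random quantities hold in probability. Condition on a split with $b_r:=\sum_{V_r}\theta_i\asymp\|\theta\|_1/\log n$ for $1\le r\le4$ and $\sum_{V_0}\theta_i^2\sim\|\theta\|^2$. This holds with probability tending to one. By orthogonality, restricting $Z_m$ to $V_0$ changes it by $o_P(1)$.

On $V_0$ we have $\hat\theta^{(r)}=(1+O_P(1/b_r))(\theta+e^{(r)})$. The errors $e_i^{(r)}$ are independent and centered, with variance at most $\theta_i/b_r$. Hence $\langle\hat\theta^{(1)},\hat\theta^{(2)}\rangle/\|\theta\|^2\to1$. Dropping superscripts,

$$E:=\theta\theta'-\hat\theta\hat\theta'=-(e\theta'+\theta e'+ee')+E_1,\qquad\|E\|_F\lesssim\|\theta\|,\quad\|E_1\|_F\lesssim1.$$

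These matrices are independent of $W=A-\theta\theta'$ on $V_0$. Expand the numerator of $\widehat Z_m$ in $W$ and $E$.

Consider a term containing both. A path of $i$ consecutive $E$-edges, summed over its interior nodes, is bounded entrywise by a matrix of Frobenius norm $\lesssim\|\theta\|^i$. Each interior node of a $W$-path contributes $\|\theta\|^2$ to the conditional variance. That variance is therefore $\lesssim\|\theta\|^{2m-2}$.

In the term containing only $E$, the parts involving $E_1$ are $\lesssim\|\theta\|^{m-1}$. What remains is $3^m$ sums $\sum_{\text{distinct}}\prod_ry^{(r)}_{i_r}$. Each $y_i^{(r)}$ is $\theta_i^2$, or $\theta_i$ times an error, or a product of two independent errors. At most $m$ of the $2m$ factors are $\theta$'s. Two tuples are uncorrelated unless their random positions use the same nodes.

The three kinds of position contribute $\lesssim\|\theta\|^4$, $\|\theta\|^2/b_1$ and $1/b_1$, respectively, to the second moment. At least one position is random, so the second moment is $\lesssim\|\theta\|^{2m}/b_1$. By (3), $\widehat Z_m-Z_m\to0$ in probability under the null.

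For fixed $u>0$, the event $\{|\widehat Z_m-Z_m|>u\}$ is thus an efficient test of vanishing level. Theorem 3.3, with $\alpha$ arbitrarily small, shows that its probability also vanishes under the alternative. Theorem 3.2 completes the proof.

**(b)** For positive semidefinite layers, $\operatorname{tr}(\kappa_a^4)\le\sigma\operatorname{tr}(\kappa_a^3)$. So $\tau_4\le\eta\tau_3$ and $\|\tau\|=\tau_3+o(1)$. If instead $\tau_3\to0$, then $\|\tau\|=\tau_4+o(1)$. Apply (a) and Theorem 3.2.

**(c)** If $\|\tau\|$ is bounded along a subsequence, apply Theorem 3.3. Otherwise, delete edges at random, which rescales $\theta$, so that $\|\tau\|$ equals a constant $B\ge1$. Conditions (3)–(5) persist, because $\|\tau\|\le\eta^3\|\theta\|^2$. Theorem 3.2 gives a test with total error $2\Phi(-B/2)+o(1)$. Let $B\to\infty$ slowly. $\square$

**Corollary 3.2.** Let model $a$ merge the labels $1,\dots,a$ into one label of probability $q_a=\pi_1+\dots+\pi_a$. Model $K$ is the null and model $1$ is the alternative.

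Condition on the labels of model $a$. Passing to model $a-1$ adds, on the merged class, the kernel $(\delta/q_a)y_iy_j$, where $y_i$ is the standardized indicator of label $a$. This is a layer satisfying (4), with norm at most $|\delta|/\pi_1$.

Apply (11) to the test that resamples all pairs not inside the merged class from their model-$a$ probabilities and then runs $f$. The step changes the rejection probability by $O((|\delta|\|\theta\|)^3+n^{-2})$. Summing over $a$ gives the first claim.

For the second, the full kernel satisfies all the conditions used in Appendix A, and $\tau_4\le\eta|\tau_3|$. Thin the edges as in (c) and use $Z_3$. $\square$

## C. Proof of the Lemmas

### C.1. Proof of Lemma 4.1

**Claim 1.** *Along admissible sequences, efficient algorithms find $S$ with negligible probability.*

For the ordinary conjecture this is due to Hirahara and Shimizu (2024). We use their embedding idea to cover both versions.

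Suppose an algorithm succeeds with probability $\beta\ge N^{-C}$ infinitely often. Put $g=\lceil N^\gamma\rceil$ and $N_0=k\lceil N/(gk)\rceil$. The pair $(N_0,k)$ is admissible. Embed an instance $(G_0,S_0)$ of this size into $[N]$ by a uniform injection, preserving parts if there are any, and fill in the other pairs with coin flips. The result $(G,S)$ is $\mathrm{PC}(N,k)$ and is independent of $S_0$. Let $\mathcal A$ be the event that the algorithm succeeds on $G$.

Given $S$, the injection is independent of $G$ and $\mathcal A$. Its image contains any given non-clique pair with probability at most $2/g$. Shearer's inequality says that restricting a law on bits to an independent random set of coordinates, each included with probability at most $q$, multiplies its divergence from uniform by at most $q$ on average. With convexity, this gives

$$\mathrm{KL}\big(\mathcal L(G_0,S_0\mid\mathcal A)\,\big\|\,\mathcal L(G_0,S_0)\big)\le(2/g)\log(1/\beta)\to0.$$

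By Pinsker's inequality, $\mathbb P(\mathcal A\mid G_0,S_0)\ge\beta/2$ with probability tending to one. Repeating the embedding $N^{C+1}$ times then finds $S_0$. We can recognize it, because with probability tending to one it is the only $k$-clique of $G_0$. This contradicts the conjecture.

**Claim 2.** *Fix $D$, $c>0$ and a number of hints. Any efficiently computed tensor $s$ of order $D$ satisfies $|\langle s,1_S^{\otimes D}\rangle|\le N^c\|s\|$ w.o.p., where $\|s\|$ is the Euclidean norm.*

Let $D=1$. Split an instance of $\mathrm{PC}(2N,2k)$ into halves $V,V'$, respecting parts. With inverse polynomial probability, each half contains $k$ clique vertices and a fixed number of randomly guessed vertices of $V'$ lie in the clique. Their $\pm1$ adjacency rows into $V$ are hints for the instance on $V$. Compute $s$.

For every other $z\in V'$, the row $y_z$ is independent of $s$ given $S$. By Hoeffding's inequality, w.o.p.

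$$\langle s,y_z\rangle=1\{z\in S\}\langle s,1_{S\cap V}\rangle+O(\|s\|\log N).$$

If $s$ violates the claim, thresholding reveals $S\cap V'$, whose common neighbors in $V$ are w.o.p. exactly $S\cap V$. By Claim 1, violations have negligible probability.

Now let $D>1$, and write $s(y)$ for the contraction of the first index with $y$. We first show that $\|s(1_S)\|\le N^{c/2}\|s\|$ w.o.p. Contract the other $D-1$ indices with an array of independent signs to get a vector $w$. Markov's inequality gives $\|w\|\le4\|s\|$ with probability at least $15/16$. The Paley–Zygmund inequality gives $|\langle w,1_S\rangle|\ge\|s(1_S)\|/2$ with probability at least $3/16$. Both hold with probability at least $1/8$, so the bound follows from the case $D=1$.

Take one more hint $y$. With probability at least $3/4$, we have $\|s(y)\|\le\|s(1_S)\|+2\|s\|$. Since $y-1_S$ is symmetric, with probability at least $1/2$,

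$$|\langle s(y),1_S^{\otimes(D-1)}\rangle|\ge|\langle s,1_S^{\otimes D}\rangle|.$$

So, outside a negligible event, a violation at order $D$ yields a violation at order $D-1$ with exponent $c/3$, with probability at least $1/4$. Induction proves Claim 2.

**Proof of the lemma.** Fix the algorithm's coins to maximize the expectation. In the partite case, set $s_T=0$ whenever $T$ meets a part twice. Take an admissible instance $\mathrm{PC}(gN,gk)$ with clique $S^*$ and a hint, where $g=\lceil N^\gamma\rceil$.

Let $U$ be a uniform $N$-subset, or a uniform union of $k$ parts. Let $s^U$ be the algorithm's output on $U$, stored as a tensor on increasing tuples. Let $w$ be the average of $s^U\otimes s^U$ over $g^D$ independent choices of $U$.

Each relevant $T$ lies in an independent copy $U'$ with probability at most $g^{-D}$. Hence

$$\mathbb E\|w\|^2\le g^{-D}+\mathbb E\langle s^U,s^{U'}\rangle^2\le g^{-D}+\mathbb E\sum_{T\subseteq U'}(s^U_T)^2\le2g^{-D}.$$

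Claim 2, at order $2D$, gives

$$\mathbb E\Big(\sum_{T\subseteq S^*}s_T^U\Big)^2=\mathbb E\langle w,1_{S^*}^{\otimes2D}\rangle\le2N^{1/2}g^{-D/2}.$$

The most likely value of $|U\cap S^*|$ is $k$, so this value has probability at least $1/(N+1)$. Conditional on it, the graph on $U$ is $\mathrm{PC}(N,k)$. The integrand is nonnegative, and the lemma follows. $\square$

### C.2. Proof of Lemma 4.2

Here $\lesssim$ hides powers of $\log n$ and holds w.o.p. We use the matrix Bernstein and Chernoff inequalities (Tropp, 2012) in the following form. Let $B_i$ be independent matrices of polynomial dimension, with norms at most $B$.

- If they are centered, then $\|\sum B_i\|^2\lesssim\|\sum\mathbb EB_iB_i'\|+\|\sum\mathbb EB_i'B_i\|+B^2$.
- If they are positive semidefinite, then $\|\sum B_i\|\lesssim\|\sum\mathbb EB_i\|+B$. By truncation, the bound $B$ need only hold w.o.p. in this case.

For a left node $u$ and a type $z$, let $Q_u(z)=(\kappa_*(z,\zeta_{vy}))_{v\sim u,\,y\in[r]}$. Its entries are independent and centered, so $\|Q_u(z)\|^2\lesssim rs+b^2$ for all $u,z$.

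Condition on the right-hand types. The matrix is then a sum over $(u,x)$ of independent centered matrices, each with the single nonzero block $Q_u(\zeta_{ux})$. The two variance terms are

$$r\max_u\|\mathbb E_zQ_u(z)Q_u(z)'\|\qquad\text{and}\qquad\Big\|\sum_u\mathbb E_zQ_u(z)'Q_u(z)\Big\|.$$

For at most $r$ independent types $\zeta_i$, the Gram matrix $(\kappa_*^2(\zeta_i,\zeta_j))_{ij}$ is positive semidefinite and has mean $\|\kappa_*\|^2I$. Its trace is $\lesssim rs^2+s$.

The matrix $\mathbb E_zQ_uQ_u'$ is a sum of $r$ independent Gram matrices, one for each $y$. The matrix $\sum_u\mathbb E_zQ_u'Q_u$ is a sum of independent Gram matrices, one for each $v$, with weights $\deg v\le r$ totaling at most $r^2$. So both variance terms are $\lesssim r^2s^2+rs$. $\square$

### C.3. Proof of Lemma 4.3

The first claim follows from centering. Otherwise, write $v=v(H)$ and $e=e(H)$. Let each vertex pick two incident edges, so as to maximize the number $j$ of edges picked from both ends. Then $2(v-j)$ edges are picked once, and $u=e-2v+j\ge0$ are not picked.

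No vertex both makes and receives a one-sided pick, since redirecting its pick would increase $j$. Bound each unpicked edge by $\eta$. Integrate the vertices one at a time, starting with those that make one-sided picks, and apply Cauchy–Schwarz to the two picked edges each time. An edge picked once contributes at most $\sqrt\sigma$. An edge picked twice contributes $\|\kappa\|$. Therefore

$$\|\theta\|^v|\langle\kappa\rangle_H|\le\|\theta\|^v\|\kappa\|^j\sigma^{v-j}\eta^u\le x^j\eta^{v-j+u}.$$

This is at most $\eta^{v+u}\le\eta^{e/2}$.

The number $j$ is at least the number of edges in any subgraph of maximum degree two. A triangle has $j=3$. If $v\ge4$, then $H$ contains either a cycle of length at least four, or a triangle and a disjoint edge, so $j\ge4$. Finally, $v+u\ge5$ unless $H$ is a triangle or quadrilateral. The remaining bounds follow. $\square$

### C.4. Proof of Lemma 5.1

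Expand a mixed moment as a sum over lists of cycles of total length $\ell$. A term vanishes unless every edge is used at least twice, so the union has $v\le\ell/2$ vertices. All its degrees are at least two. Each overlap pattern therefore contributes $O(\|\theta\|^{2v-\ell})$.

Only patterns with $v=\ell/2$ survive. In these, every vertex lies on exactly two cycles, which forces the cycles to form vertex-disjoint identical pairs. Since $\sum_{m\text{-cycles }H}\theta^H\sim\|\theta\|^{2m}/(2m)$, each pairing contributes $1+o(1)$. These are the moments of $N(0,I_2)$. $\square$
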